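\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mbf}{\mathbf}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]

\title{Universality for Weakly and Strongly Non-Hermitian\\ Band Matrices: Bulk Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $H_1+i\sqrt{\tau_N}H_2$, where $H_1$ and $H_2$ are complex Hermitian random band matrices of size $N$ and bandwidth $W\geq N^{1/2+\epsilon}$. The two matrices may be correlated with each other, and their entries need not be Gaussian or have a density. We prove that the eigenvalue process in the bulk converges to the Fyodorov--Khoruzhenko--Sommers process when $N\tau_N$ has a finite positive limit, and to the Ginibre process throughout the range $N^{-1+\epsilon}\leq\tau_N\leq1$. This covers band matrices with independent entries and the Hatano--Nelson model of a wire in an imaginary vector potential.
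\end{abstract}

\section{Introduction}
A particle in a disordered ring with an imaginary vector potential has a non-Hermitian Hamiltonian: hops in one direction are amplified and hops in the other are damped. This model is due to Hatano and Nelson \cite{HN}. Efetov \cite{Ef} computed its eigenvalue density by supersymmetry, for a metallic sample in a weak field. Without time reversal symmetry his answer agrees with that of Fyodorov, Khoruzhenko and Sommers \cite{FKS} for $V_1+i\sqrt{\tau_N}V_2$, where $V_1,V_2$ are independent GUE matrices and $N\tau_N\to\alpha^2$. Near $E\in(-2,2)$ and on the scale $1/N$, the eigenvalues of this Gaussian matrix converge to the determinantal process with kernel
\begin{equation}\label{eq:Kweak}
K_{\alpha,E}(w_1,w_2)=\frac{e^{-[(\Im w_1)^2+(\Im w_2)^2]/4\alpha^2}}{(2\pi)^{3/2}\alpha}\int_{|u|\leq\sqrt{1-E^2/4}}e^{-2\alpha^2u^2-iu(w_1-\bar w_2)}du.
\end{equation}
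As $\alpha$ grows, this process passes from the sine process to the Ginibre process, whose kernel is
\begin{equation}\label{eq:KGin}
K_{\rm Gin}(w_1,w_2)=\pi^{-1}e^{w_1\bar w_2-|w_1|^2/2-|w_2|^2/2}.
\end{equation}
Unlike the Gaussian matrix, the ring has a geometry, and its anti-Hermitian part is a function of its Hermitian part. The agreement suggests that \eqref{eq:Kweak} and \eqref{eq:KGin} describe such systems in general, provided that their Hermitian counterparts are delocalised.

Most rigorous results concern mean-field matrices. Universality of \eqref{eq:Kweak} was conjectured in \cite{FKS2}. It was proved for ensembles with trace constraints by Akemann, Cikovic and Venker \cite{ACV}, and for independent Wigner matrices with smooth densities by Osman \cite{Os}, whose paper is our starting point. Maltsev and Osman \cite{MO} obtained \eqref{eq:KGin} for i.i.d.\ matrices, removing the moment matching condition of Tao and Vu \cite{TV}.

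The standard model of a wire is a band matrix of size $N$ and bandwidth $W$. In the Hermitian case, Yau and Yin \cite{YY} and Erd\H{o}s and Riabov \cite{ER} proved delocalisation and universality for $W\geq N^{1/2+\epsilon}$, and Drogin \cite{Dr} proved localisation for $W\ll N^{1/2}$. In the non-Hermitian case, M.~and T.~Shcherbina \cite{SS} located the same threshold for characteristic polynomials of Gaussian band matrices. Han proved the circular law for wide bands \cite{Han1}, and Poisson and Ginibre statistics for Gaussian block band matrices \cite{Han2}. To our knowledge neither \eqref{eq:Kweak} nor \eqref{eq:KGin} has appeared in the literature for band matrices with general entries.

In this paper we establish both limits for $W\geq N^{1/2+\epsilon}$, with general entries, a general translation invariant profile, and correlated Hermitian and anti-Hermitian parts. As in \cite{EPRSY,Os} there are three steps: a local law, universality with a Gaussian component, and comparison.

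The local law must control many slowly relaxing Fourier modes. We integrate by parts in $\mc HY-\mc S[Y]\mc H$, where $\mc H$ is the Hermitisation and $\mc S[Y]=\E\,\mc HY\mc H$. The variance of this matrix is exactly as small as the relaxation rate of the mode $Y$. It plays the role of the Ward identity in the theory of disordered conductors \cite{VW}.

The second step does not use the partial Schur decomposition of \cite{MO,Os}. For strong non-Hermiticity we show instead that the smallest singular values and their singular vectors can be resampled from a local Gibbs measure. The eigenvalues are then the zeros of a pencil made of the Bessel process and a Gaussian matrix.

Several tools are borrowed. Fourier modes were used for band matrices in \cite{HM}, recursive moment estimates in \cite{HKR}, and the reduction of long resolvent chains to eigenvector overlaps in \cite{CES}; see \cite{CEHS} for singular vector overlaps of i.i.d.\ matrices. Local Gibbs measures appear in \cite{ERSY,BEY}. The convergence of Stieltjes transforms and characteristic polynomials in Section \ref{sec:p} follows ideas of \cite{AW,BMP,CNN}.

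\paragraph{Notation}
Matrices are indexed by $\mathbb Z_N$, and $|u|$ is the distance from $u\in\mathbb Z_N$ to $0$. Momenta $k\in\frac{2\pi}{N}\mathbb Z_N$ are taken in $(-\pi,\pi]$, and $\br k=\min(1,W|k|)$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $|M|^2=M^*M$. A $2N\times2N$ matrix $P$ has $2\times2$ blocks $P_{xy}$. We write $E_{ij}$ for matrix units and $\sigma_X,\sigma_Y$ for Pauli matrices, and identify a $2\times2$ matrix $R$ with $R\otimes1_N$. GUE matrices have entries of variance $1/N$, and $\Xi$ is a matrix of i.i.d.\ standard complex Gaussians, independent of everything else. An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\leq N^\beta Y$ w.o.p.\ for every $\beta>0$.

Fix $0<\epsilon<1/2$ and let $N^{1/2+\epsilon}\leq W\leq N$. The class $\mc B_{N,W}$ consists of the pairs $(H_1,H_2)$ of Hermitian random matrices that satisfy the following, with constants independent of $N$.

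\paragraph{B0:} The vectors $\xi_{xy}=((H_1)_{xy},(H_2)_{xy})$, one for each unordered pair $\{x,y\}$, are independent and centred. They vanish for $|x-y|>W$, and $\E|\xi_{xy}|^p\leq C_pW^{-p/2}$ for all $p$.

\paragraph{B1:} We have $\E(H_j)_{xy}(H_l)_{xy}=0$ for $x\neq y$, and
\[
\E(H_j)_{xy}(H_l)_{yx}=S_{jl}(x-y),\qquad\sum_uS_{jl}(u)=\delta_{jl}.
\]

\paragraph{B2:} We have $\sum_u|S_{jl}(u+1)-S_{jl}(u)|\leq C/W$.

\medskip
Two independent GUE matrices belong to $\mc B_{N,N}$. For $\tau=\tau_N\in[0,1]$ put
\[
A=\frac{H_1+i\sqrt\tau H_2}{\sqrt{1+\tau}},\qquad\rho=\frac{1-\tau}{1+\tau},\qquad v_0^2=1-\Big(\frac{\Re z}{1+\rho}\Big)^2-\Big(\frac{\Im z}{1-\rho}\Big)^2,
\]
where the last term is omitted for real $z$. We look at the eigenvalues near $z=z_N$ on a scale $\ell=\ell_N$, in one of two cases.
\begin{itemize}
\item[(W)] $N\tau\to\alpha^2\in(0,\infty)$, $z=E\in(-2,2)$ and $\ell=1/N$. Let $\Pi$ be the determinantal process with kernel $K_{\alpha,E}$.
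\item[(S)] $N^{-1+\epsilon}\leq\tau\leq1$, $v_0\geq\epsilon$ and $\ell=\sqrt{(1-\rho^2)/N}$. Let $\Pi$ be the determinantal process with kernel $K_{\rm Gin}$.
\end{itemize}
For $\mbf t=(t_1,t_2)\in[0,1]^2$, define $A_{\mbf t}$ by replacing $H_j$ with $H_j^{\mbf t}=\sqrt{1-t_j}H_j+\sqrt{t_j}V_j$, where $V_1,V_2$ are GUE matrices independent of each other and of $(H_1,H_2)$.

\begin{theorem}\label{thm1}
Let $(H_1,H_2)\in\mc B_{N,W}$ and $K=\lfloor N^{\epsilon/100}\rfloor$. Take $\mbf t=(0,1)$ in case (W) and $t_1=\tau t_2=K^6/N$ in case (S), and put $M(w)=N(A_{\mbf t}-z-\ell w)$. There is a random entire function $Z$, almost surely not identically zero, whose zeros have the law of $\Pi$ and which has the following property. For every $R$ there are random functions $h_N$, analytic and without zeros near $\{|w|\leq R\}$, such that $\det M(w)/h_N(w)\to Z(w)$ in distribution, uniformly in $|w|\leq R$, and
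\begin{equation}\label{eq:tight}
\int_{|w|=R}\frac{\det(|M(w)|^2+1)}{|h_N(w)|^2}\,|dw|\quad\text{is tight.}
\end{equation}
\end{theorem}

Removing the Gaussian component gives our main result.

\begin{theorem}\label{thm2}
Let $W\geq N^{1/2+\epsilon}$, $(H_1,H_2)\in\mc B_{N,W}$, and let $z_1,\dots,z_N$ be the eigenvalues of $A$. In both cases (W) and (S), the point process $\sum_j\delta_{(z_j-z)/\ell}$ converges in distribution to $\Pi$ in the vague topology.
\end{theorem}

The choice $\tau=1$ includes band matrices with independent centred entries, $\E A_{xy}^2=0$ and $\E|A_{xy}|^2=S(x-y)$, where $S$ need not be even.

For the Hatano--Nelson model let $W<N/2$, and let $H$ be a single Hermitian band matrix satisfying the conditions imposed on $H_1$, with profile $S$. Put $H^h_{xy}=e^{hu}H_{xy}$, where $u=x-y\in[-W,W]$. Then $H^h=c_1H_1+ic_2H_2$, with $(H_1)_{xy}=\cosh(hu)H_{xy}/c_1$, $(H_2)_{xy}=-i\sinh(hu)H_{xy}/c_2$ and $c_1,c_2$ fixed by B1. The profile $S_{12}$ is odd, and $c_2\asymp hW$ for $0<h\leq C/W$. Hence $(H_1,H_2)\in\mc B_{N,W}$, and $\tau=c_2^2/c_1^2$.

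\begin{corollary}\label{cor}
Let $\sigma^2=\sum_uu^2S(u)$ and $\rho^{-1}=\sum_uS(u)\cosh(2hu)$. Theorem \ref{thm2} applies to $A=\sqrt\rho\,H^h$, in case (W) if $h\sigma\sqrt N\to\alpha$ and in case (S) if $N^{-1/2+\epsilon}\leq hW\leq C$.
\end{corollary}

We prove convergence of point processes, not of their moments. We do not treat real matrices, or sequences for which $N\tau_N$ diverges more slowly than every power of $N$.

\section{Preliminaries}
Write $\mbf H=(H_1,H_2,V_1,V_2)$. Let $\wt{\mbf H}$ be an independent copy, $\wt\E$ the expectation over it, and $\wt\partial$ the derivative in the direction $\wt{\mbf H}$. A \emph{noise} is a matrix $\mc N$ with blocks $\mc N_{xy}=\sum_j\big(b_j^{xy}(H_j)_{xy}+c_j^{xy}(V_j)_{xy}\big)$, where the coefficients are deterministic $2\times2$ matrices. Its \emph{size} is $\sum_x\max_{j,|y-x|\leq W}\|b^{xy}_j\|$. For a matrix function $P(\mbf H)$ set
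\[
\underline{\tr\mc NP}=\tr\mc NP-\wt\E\tr\wt{\mc N}\,\wt\partial P.
\]
A \emph{modification} of $\mbf H$ is obtained by reversing the signs of some of the $\xi_{xy}$, which preserves B0--B2, and multiplying at most two of them by numbers in $[0,1]$. Let $[P]_r$ be the supremum, over modifications, of the $L^r$ norms of the entries of $P$ and of their partial derivatives up to order five.

\begin{lemma}\label{lem:ibp}
Let $P$ be smooth with polynomially bounded derivatives, and suppose $P(D\mbf HD)=DP(\mbf H)D$ for all diagonal $N\times N$ sign matrices $D$. For $r>1$,
\[
|\E\,\underline{\tr\mc NP}|\leq C_r\,\mathrm{size}(\mc N)\,W^{-1}[P]_r.
\]
\end{lemma}
\begin{proof}
The terms with $V_j$ cancel by Gaussian integration by parts. Expand $P_{yx}$ and its first derivatives around $\xi_{xy}=0$. Apart from the factor $\max_j\|b_j^{xy}\|$, the block $(x,y)$ contributes $O(W^{-3/2})\max|\E\Psi|+O(W^{-2}[P]_r)$, where $\Psi$ ranges over the second derivatives of $P_{yx}$ in $\xi_{xy}$ at $\xi_{xy}=0$. This is sufficient for $x=y$.

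For $x\neq y$, $\Psi$ changes sign when the off-diagonal entries in row and column $x$ of $\mbf H$ change sign. This operation preserves the law of $V_1,V_2$. Reverse the at most $2W$ vectors $\xi_{xu}$ one at a time. Since $\xi_{xu}$ and $-\xi_{xu}$ have the same first two moments, each step changes $\E\Psi$ by $O(W^{-3/2}[P]_r)$. Thus $|\E\Psi|\leq CW^{-1/2}[P]_r$. Summing over $x$ and $y$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:det}
For a square matrix $M$ and $y\geq0$ we have $\det(|M|^2+y^2)\leq\E|\det(M+y\Xi)|^2$. If $y\leq1$, then
\[
0\leq\det(|M|^2+y^2)-|\det M|^2\leq y^2\det(|M|^2+1).
\]
If $M$ is analytic in $w$, then $\log\det(|M|^2+1)$ is subharmonic.
\end{lemma}
\begin{proof}
By the Cauchy--Binet formula, $\det(|M|^2+y^2)=\sum_{|I|=|J|}y^{2|I|}|\det M_{I^cJ^c}|^2$. The expectation is the same sum with additional factors $|I|!$.
\end{proof}

We also quote three known results.

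\begin{lemma}[Preston \cite{Pr}]\label{lem:preston}
If probability densities on $\mathbb R^K$ satisfy $f_2(x\vee y)f_1(x\wedge y)\geq f_2(x)f_1(y)$ for all $x,y$, then $\int\phi f_2\geq\int\phi f_1$ for every bounded increasing $\phi$.
\end{lemma}

\begin{lemma}\label{lem:gauss}
For independent GUE matrices $H_1,H_2$, Theorem \ref{thm2} holds in case (W) \cite{FKS,ACV} and in case (S) with $\tau=1$, $z=0$ \cite{Gi}. In the latter case let $s_1^G\leq s_2^G\leq\cdots$ be the singular values of $NA$. Their finite dimensional distributions converge to those of the Bessel process $0<\mf b_1<\mf b_2<\cdots$ \cite{Fo}, and $\max_jj/s_j^G$ is tight \cite{Sz}.
\end{lemma}

\begin{lemma}[Bourgade and Huang \cite{BH}]\label{lem:BH}
Let $s_N(w)=c+\sum_{a=1}^N(x_a-w)^{-1}$, where $c\in\mathbb R$ and the $x_a$ are real and random. Suppose that for every $n\geq1$, locally uniformly in $w_1,\dots,w_n\in\mathbb C\setminus\mathbb R$,
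\[
\E\Big[(s_N(w_1)^2+1)\prod_{j\geq2}s_N(w_j)+\sum_{j\geq2}\partial_{w_j}\frac{s_N(w_1)-s_N(w_j)}{w_1-w_j}\prod_{l\neq1,j}s_N(w_l)\Big]\to0.
\]
Then $\sum_a\delta_{x_a}$ converges in distribution to the determinantal sine process of intensity $1/\pi$.
\end{lemma}

\section{Properties of $\mc B_{N,W}$}\label{sec:prop}
The estimates of this section are uniform in $(H_1,H_2)\in\mc B_{N,W}$, $\tau\in[0,1]$, $z$ with $v_0\geq c$, and $\mbf t$ with
\begin{equation}\label{eq:t}
t:=t_1+\tau t_2\leq N^{-1+\epsilon/2}.
\end{equation}
With $\Sigma_1=\sigma_X/\sqrt{1+\tau}$ and $\Sigma_2=-\sqrt\tau\sigma_Y/\sqrt{1+\tau}$, define
\[
\mc H=\begin{pmatrix}0&A_{\mbf t}\\A_{\mbf t}^*&0\end{pmatrix}=\sum_j\Sigma_j\otimes H_j^{\mbf t},\qquad\mc Z=\begin{pmatrix}0&z\\\bar z&0\end{pmatrix},\qquad G_y=(\mc H-\mc Z-iy)^{-1}.
\]
The two diagonal $N\times N$ blocks of $G_y$ form $i\Im G_y$ and have equal traces, so
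\[
\mf g_y:=\frac1N\sum_x(G_y)_{xx}=\begin{pmatrix}iv_y&b_y\\\bar b_y&iv_y\end{pmatrix},\qquad v_y>0\ \text{ for }y>0.
\]
The map $\mc S[P]=\wt\E\,\wt{\mc H}P\wt{\mc H}$ depends only on the blocks $P_{xx}$, and satisfies $\mc S[1]=1$ and $\tr Q\mc S[P]=\tr\mc S[Q]P$. Let $S(x-y)=\E|(A_{\mbf t})_{xy}|^2$, $T(x-y)=\E(A_{\mbf t})_{xy}(A_{\mbf t})_{yx}$, $\hat S(k)=\sum_uS(u)e^{-iku}$ and $e_k=\diag(e^{ikx})$. Then
\begin{equation}\label{eq:S}
\mc S[R\otimes e_k]=\begin{pmatrix}\hat S(k)R_{22}&\hat T(k)R_{21}\\\overline{\hat T(k)}R_{12}&\overline{\hat S(k)}R_{11}\end{pmatrix}\otimes e_k,\qquad\hat S(0)=1,\quad\hat T(0)=\rho.
\end{equation}
Put $\nu_1(k)^2=1-|\hat S(k)|^2$ and $\nu_2(k)^2=1-|\hat T(k)|^2$.

\begin{lemma}\label{lem:fourier}
We have $|\hat S(k)|+|\hat T(k)|\leq C/(W|k|)$, and
\[
|\hat S(k)-1|\leq C\br k(\br k+\sqrt\tau),\quad|\hat T(k)-\rho|\leq C\br k^2,\quad\nu_1(k)\geq c\br k,\quad\nu_2(k)\geq c(\br k+\sqrt\tau).
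\]
\end{lemma}
\begin{proof}
The case $k=0$ is clear. For $k\neq0$ only the band parts $S_b,T_b$ of $S,T$ contribute. Their values and total variations are $O(1/W)$, so the first bound is a summation by parts. Their sums differ from $1$ and $\rho$ by $O(t)=O(\br k^2)$, the function $T_b$ is even, and the odd part of $S_b$ is $O(\sqrt\tau/W)$. This gives the next two bounds.

For the lower bounds we may assume that $W|k|$ is bounded. Since $2|T_b(u)|\leq S_b(u)+S_b(-u)$, both $|\hat S|$ and $|\hat T|$ are at most $\max_\phi\sum_uS_b(u)|\cos(ku-\phi)|$. For small $c$, the $u$ with $|\cos(ku-\phi)|>1-c\br k^2$ carry $S_b$-mass at most $1/2$. Hence $|\hat S|,|\hat T|\leq1-c\br k^2/2$. Finally $1-|\hat T|\geq\tau-C\br k^2$, because $1-\rho\geq\tau$.
\end{proof}

Fix a scale $\eta>0$ and put
\[
\bar\eta=\min(\eta,1),\qquad\lambda_j(k)^2=\nu_j(k)^2+\bar\eta,\qquad\delta=\frac{\sqrt N\log N}{W},\qquad\psi=\delta+\frac1{\sqrt{N\bar\eta}}.
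\]
For $\mf a=(k,i,j)$ let $Y_{\mf a}=N^{-1/2}E_{ij}\otimes e_k$. These matrices form an orthonormal basis of the matrices supported on the blocks $P_{xx}$. Let $(\nu_{\mf a},\lambda_{\mf a})$ be $(\nu_1(k),\lambda_1(k))$ if $i=j$ and $(\nu_2(k),\lambda_2(k))$ otherwise. The \emph{observables} at scale $\eta$ are the Fourier observables $B_{\mf a}=\lambda_{\mf a}Y_{\mf a}$ and the $2N\times2N$ matrix units.

A noise has \emph{mass} at most $\mu$ if $\E\,\mc N_{ab}\mc H_{cd}=\sum\gamma B_{ad}B'_{cb}$, a finite sum over observables $B$ and Fourier observables $B'$ with $\sum|\gamma|\leq\mu$. In that case
\begin{equation}\label{eq:contract}
\wt\E\tr\wt{\mc N}P\wt{\mc H}Q=\sum\gamma\tr(B'P)\tr(BQ),\qquad\wt\E\tr(\wt{\mc N}P)\tr(\wt{\mc H}Q)=\sum\gamma\tr PBQB'.
\end{equation}
By B1 every noise has such an expansion in Fourier observables alone, with
\begin{equation}\label{eq:mass}
\sum|\gamma|=\sum_{\mf b,\mf c}\frac{|\E\tr Y_{\mf b}\mc NY_{\mf c}\mc H|}{\lambda_{\mf b}\lambda_{\mf c}}.
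\end{equation}

\begin{lemma}[Noise estimates]\label{lem:noise}
The noises
\[
\mc N_{\mf a}=\lambda_{\mf a}^{-1}(\mc HY_{\mf a}-\mc S[Y_{\mf a}]\mc H),\qquad\mc N'_{\mf a}=\bar\eta\lambda_{\mf a}^{-1}\mc S[Y_{\mf a}]\mc H,\qquad(E_{ij}\otimes E_{xx})\mc H
\]
have size $O(\sqrt N)$ and mass $O(\psi)$. For the first two, Fourier observables suffice.
\end{lemma}
\begin{proof}
Lemma \ref{lem:fourier} gives
\begin{equation}\label{eq:sum}
\frac1{\sqrt N}\sum_q\frac{\min(1,1/(W|q|))}{\lambda_j(q)}\leq C\psi.
\end{equation}
For the third noise, expand $\mc S[P]_{xx}=\sum_{\mf c}\mc S[Y_{\mf c}]_{xx}\tr(Y_{\mf c}^*P)$ and use \eqref{eq:sum}. For the other two, the momenta $k,q_{\mf b},q_{\mf c}$ of $\mf a,\mf b,\mf c$ in \eqref{eq:mass} must add up to zero. The claim for $\mc N_{\mf a}'$ follows from \eqref{eq:sum} and $\bar\eta\leq\lambda_{\mf a}\lambda_{\mf b}$.

Write $Y_{\mf a}=N^{-1/2}R\otimes e_k$ and $\mc S[R\otimes e_k]=R'\otimes e_k$. Then
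\[
(\mc N_{\mf a})_{xy}=N^{-1/2}e^{ikx}\sum_jf_j(x-y)(H_j^{\mbf t})_{xy},\qquad f_j(u)=\lambda_{\mf a}^{-1}(e^{-iku}\Sigma_jR-R'\Sigma_j).
\]
At $k=0$ the difference $\Sigma_jR-R'\Sigma_j$ vanishes for diagonal $R$, and is $O(\sqrt\tau)$ otherwise. For $|u|\leq W$, a nonzero $k$ changes the bracket by $O(\br k)$. Hence $f_j=O(1)$ on the band, which bounds the size.

For the mass, note that $\mc S[1]=1$ implies
\[
\E\,\mc N_{\mf a}\mc H=0,\qquad\E\|\mc HY_{\mf a}-\mc S[Y_{\mf a}]\mc H\|_2^2=\|Y_{\mf a}\|_2^2-\|\mc S[Y_{\mf a}]\|_2^2=\nu_{\mf a}^2.
\]
By the first identity we may replace $Y_{\mf c}\mc H$ in \eqref{eq:mass} with $Y_{\mf c}\mc H-\mc H\mc S[Y_{\mf c}]$. By the second identity and Cauchy--Schwarz, each term of \eqref{eq:mass} is then at most $N^{-1/2}/\lambda_{\mf b}$. The terms with $W|q_{\mf b}|\leq1$ or $W|q_{\mf c}|\leq1$ therefore add up to $O(\psi)$.

In the remaining terms $\lambda_{\mf b},\lambda_{\mf c}\geq c$, the matrices $V_j$ do not contribute, and
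\[
|\E\tr Y_{\mf b}\mc N_{\mf a}Y_{\mf c}\mc H|\leq\frac C{\sqrt N}\Big(\frac1{W|q_{\mf b}|}+\frac1{W|q_{\mf c}|}\Big).
\]
If $W|k|\geq1$, this follows from Lemma \ref{lem:fourier} applied to the two parts of $\mc N_{\mf a}$ separately. If $W|k|<1$, it follows by summation by parts, since $f_jS_{jl}$ has total variation $O(1/W)$. These terms add up to $O(\delta)$.
\end{proof}

We measure resolvents and observables with the weight $\Gamma=\Gamma_\eta=1+|G_\eta|$:
\[
\|P\|_*=\|\Gamma^{-1/2}P\Gamma^{-1/2}\|,\qquad\|B\|_\Gamma=\|\Gamma^{1/2}B\Gamma^{1/2}\|_2.
\]
We have $\|G_{\pm y}\|_*\leq1$ for $y\geq\eta$, $\|E_{ab}\|_\Gamma^2=\Gamma_{aa}\Gamma_{bb}$, and
\begin{equation}\label{eq:chain}
\begin{gathered}
|P_{ab}|\leq\|P\|_*\|E_{ab}\|_\Gamma,\qquad\|PBQ\|_*\leq\|P\|_*\|B\|_\Gamma\|Q\|_*,\\
|\tr PBQB'|\leq\|P\|_*\|Q\|_*\|B\|_\Gamma\|B'\|_\Gamma.
\end{gathered}
\end{equation}
Comparing eigenvalues shows that
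\begin{equation}\label{eq:dyadic}
\Gamma\leq C(1+\Gamma'),\qquad\Gamma'=\sum_{j\geq0:\,2^j\eta\leq1}\Im G_{2^j\eta}.
\end{equation}

\begin{lemma}[Local law]\label{lem:local}
Fix $\zeta>0$. The following hold uniformly in $N^{-1+\zeta}\leq\eta\leq y\leq1$.
\begin{enumerate}
\item W.o.p., $c\leq v_\eta\leq C$ and $|b_\eta|\leq C$.
\item The observables at scale $\eta$ satisfy
\[
\|B\|_\Gamma\prec1,\qquad\tr B_{\mf a}(G_y-\mf g_y)\prec1,\qquad\|\Gamma^{1/2}B_{\mf a}\Gamma^{1/2}\|\prec\psi^{1/24}.
\]
\item W.o.p., for all $y_1,y_2\in[N^{-1+\zeta},N^{-\zeta}\tau]$,
\[
v_{y_1}=v_0+o(1),\qquad\frac{1-\rho^2}N\tr\big(\Im G_{y_1}E_{12}\Im G_{y_2}E_{21}\big)=1+o(1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lipschitz continuity it suffices to consider scales in the grid $N^{-10}\mathbb Z\cap[N^{-1+\zeta}/2,N]$. At scale $\eta$ write $v=v_\eta$, $b=b_\eta$, and
\[
\kappa=\frac v{\eta+v},\qquad d=b+\kappa(z+\rho\bar b),\qquad\mf d=\frac{\sqrt N}{\lambda_2(0)}(d-\kappa\rho\bar d).
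\]
A calculation gives
\begin{equation}\label{eq:d}
d-\kappa\rho\bar d=(1-\kappa^2\rho^2)b+\kappa z-\kappa^2\rho\bar z=(1-\kappa^2\rho^2)(b-b_*),\quad b_*=-\frac{\kappa\Re z}{1+\kappa\rho}-\frac{i\kappa\Im z}{1-\kappa\rho}.
\end{equation}
Let $\mc T_\eta$ consist of the entries of the blocks $(G_\eta)_{xx}$ and the quantities
\[
(\eta+v)^{-1},\qquad\mf d,\qquad\tr B_{\mf a}G_\eta\quad(k\neq0),\qquad\tr G_\eta B_{\mf a}G_yB_{\mf a}^*\quad(y\geq\eta),
\]
with observables at scale $\eta$. The last of these equals $-\tr(\Im G_\eta B_{\mf a}\Im G_yB_{\mf a}^*)$. Let $\Lambda_\eta$ be the largest modulus of an element of $\bigcup_{y\geq\eta}\mc T_y$. For a sufficiently small $\beta>0$ we will show that, w.o.p.,
\begin{equation}\label{eq:improve}
\Lambda_\eta\leq N^\beta\quad\Longrightarrow\quad\Lambda_\eta\leq C.
\end{equation}
We have $\Lambda_N\leq C$ deterministically, and $\Lambda_\eta$ changes by at most $1$ between neighbouring scales. So \eqref{eq:improve} implies that w.o.p.\ $\Lambda_\eta\leq C$ on the whole grid.

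\medskip\noindent\emph{Step 1: a cutoff.}
Fix $\eta$. Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\chi_0(\sum_F|N^{-2\beta}F|^{2n_0})$, where $F$ runs over $\bigcup_{y\geq\eta}\mc T_y$ and $n_0$ is so large that there are at most $N^{2n_0\beta}$ terms. Then $\chi=1$ if $\Lambda_\eta\leq N^\beta$, and $\Lambda_\eta\leq2N^{2\beta}$ on the support of $\chi$. Write $O_*(\phi)$ for $O(N^{C\beta}\phi)$ with an absolute constant $C$ in the exponent. All $O_*$ bounds refer to the support of $\chi$.

By \eqref{eq:dyadic}, the bound $\|B_{\mf a}\|\leq CN^{-1/2}$ and the monotonicity of $\lambda_{\mf a}$ in the scale, every observable has $\|B\|_\Gamma=O_*(1)$. Call a function $f$ of $\mc H$ \emph{regular} if it is invariant under conjugation by sign matrices, if $f$ and its partial derivatives up to order five are $O_*(1)$, and if $\wt\partial f=\tr\wt{\mc H}Q$ with $\|Q\|_*=O_*(1)$. Sums, products and complex conjugates of regular functions are regular.

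By \eqref{eq:chain}, the trace of a cyclic product of resolvents $G_y$, $y\geq\eta$, alternating with two or more Fourier observables is regular. The same bounds hold for the derivatives of $\tr BG_y$. Hence $v$, $b$, $(\eta+v)^{-1}$ and $(1-\kappa)/\bar\eta$ are regular. More precisely, the derivatives of $v$, $\kappa$ and $b$ carry the additional factors $(N\bar\eta)^{-1/2}$, $(\bar\eta/N)^{1/2}$ and $N^{-1/2}/\lambda_2(0)$. Since $1-\kappa^2\rho^2=O_*(\lambda_2(0)^2)$, the middle expression in \eqref{eq:d} shows that $\mf d$ is regular. The same arguments apply at each scale $y\geq\eta$, and $\Gamma_y\leq\Gamma_\eta$. Thus every $F$ in the definition of $\chi$ is regular. So is $\chi$, because $\sum_F|N^{-2\beta}F|^{2n_0-j}\leq CN^{j\beta}$ by H\"older's inequality.

We also have $\lambda_2(0)^2=O_*(1-\kappa\rho)$, so the bound on $\mf d$ gives
\begin{equation}\label{eq:dsmall}
|d|+|b-b_*|=O_*(\psi).
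\end{equation}

\noindent\emph{Step 2: a moment estimate.}
Let $P$ be a product of at most four resolvents $G_y$, $y\geq\eta$, separated by Fourier observables. Let $\mc N_1,\mc N_2$ be noises from Lemma \ref{lem:noise}, and let $f_1,f_2,D$ be regular. We claim that
\begin{equation}\label{eq:SD}
D=\sum_jf_j\,\underline{\tr\mc N_jP}+O_*(\psi)\quad\Longrightarrow\quad\chi D=O_*(\psi^{1/6})\ \text{ w.o.p.}
\end{equation}
Put $U=\chi D$ and $\Phi=\chi U^{p-1}\bar U^p$ with $p\geq3$, so that $\E|U|^{2p}=\E D\Phi$. We have
\[
\E f_j\Phi\,\underline{\tr\mc N_jP}=\E\,\underline{\tr\mc N_j(f_j\Phi P)}+\E\wt\E\tr(\wt{\mc N}_jP)\,\wt\partial(f_j\Phi).
\]
Let $m_p$ be the maximum of $\|U\|_{L^{2p}}$ over all sign changes of the $\xi_{xy}$. The partial derivatives of $U$ are $O_*(1)$ everywhere, so $\|U\|_{L^{2p}}\leq m_p+O_*(W^{-1/2})$ for every modification. Apply Lemma \ref{lem:ibp} with $r=2p/(2p-1)$ to the first term, and \eqref{eq:contract} and \eqref{eq:chain} to the second. This gives
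\[
m_p^{2p}\leq O_*(\psi)\sum_{j=1}^6\big(m_p+O_*(W^{-1/2})\big)^{2p-j}.
\]
Thus $m_p=O_*(\psi^{1/6})$ for every $p$, and \eqref{eq:SD} follows from Markov's inequality. We take $\beta$ so small that $O_*(\psi^{1/6})=o(1)$. The conclusions of the next two steps hold w.o.p.\ on the event $\Lambda_\eta\leq N^\beta$.

\medskip\noindent\emph{Step 3: the entries.}
Let $\eta\leq1$ and $Q=\mc Z+i\eta+\mc S[\mf g_\eta]$. Apply \eqref{eq:SD} with $P=G_\eta$ and the third noise of Lemma \ref{lem:noise}. By \eqref{eq:contract} we may replace $\mc S[G_\eta]$ with $\mc S[\mf g_\eta]$, and we obtain $1+Q(G_\eta)_{xx}=o(1)$. Average over $x$ and take the $(1,1)$ entry. Using \eqref{eq:dsmall} and $\kappa(z+\rho\bar b_*)=-b_*$, we find
\begin{equation}\label{eq:v}
v(v+\eta)=1-|b_*|^2/\kappa+o(1).
\end{equation}
The functions $\kappa/(1\pm\kappa\rho)^2$ increase on $[0,1]$, so $|b_*|^2/\kappa\leq1-v_0^2$. Hence $c\leq v\leq C$ and $|b|\leq C$. Since $\|Q^{-1}\|\leq(\eta+v)^{-1}$, also $\|(G_\eta)_{xx}\|\leq C$. For $\eta>1$ the bounds on $(\eta+v)^{-1}$, $v$, $b$ and $(G_\eta)_{xx}$ are trivial. The same conclusions hold at all larger scales.

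\medskip\noindent\emph{Step 4: the Fourier modes.}
Let $P=G_{y_1}B_1G_{y_2}\cdots B_{n-1}G_{y_n}$ with $y_1=\eta\leq y_i$, and let $P_{[i,l]}$ be the subproduct from $G_{y_i}$ to $G_{y_l}$. For $j=1,2$ take $Y=Y_{\mf a}=Y_{(k,1,j)}^*$. We use the combination $\mc N_{\mf a}+\frac{1-\kappa}{\bar\eta}\mc N'_{\mf a}=\lambda_j^{-1}(\mc HY-\kappa\mc S[Y]\mc H)$. The definition of the resolvent gives
\begin{equation}\label{eq:ward}
\underline{\tr\mc N_{\mf a}P}+\frac{1-\kappa}{\bar\eta}\,\underline{\tr\mc N'_{\mf a}P}=\lambda_j^{-1}\tr Y\big(\mc E_R-\kappa\mc S[\mc E_L]\big),
\end{equation}
where
\begin{align*}
\mc E_R&=P_{[1,n-1]}B_{n-1}+P(\mc Z+iy_n)+\sum_{i=1}^nP_{[1,i]}\mc S[P_{[i,n]}],\\
\mc E_L&=B_1P_{[2,n]}+(\mc Z+i\eta)P+\sum_{i=1}^n\mc S[P_{[1,i]}]P_{[i,n]},
\end{align*}
and the first terms are $1$ when $n=1$. For each $i$, the two summands together form a contraction of the first type in \eqref{eq:contract}. At a cost $O_*(\psi)$ in \eqref{eq:ward} we may therefore drop the terms $1<i<n$, and replace the lone resolvents in the terms $i=1,n$ by $\mf g_\eta$ and $\mf g_{y_n}$. For $n=1$ we may drop the part quadratic in $G_\eta-\mf g_\eta$.

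For $n=1$, $k=0$ and $j=2$, what remains is $i(\eta+v)\mf d$. Dividing by $\eta+v$ and using \eqref{eq:SD}, we obtain $\mf d=o(1)$.

Next let $B=B_{(k,1,l)}$, and let $P$ be one of
\[
G_\eta\quad(k\neq0),\qquad G_\eta BG_{y_2},\qquad G_\eta BG_{y_2}B^*G_{y_3}BG_{y_4}.
\]
We have $\mc S[Y]B=0$ and $BY=\delta_{jl}\lambda_lE_{11}/N$. So the first terms of $\mc E_R$ and $\mc E_L$ contribute $\delta_{jl}\varsigma$, where in the three cases
\[
\varsigma=0,\qquad\varsigma=iv,\qquad\varsigma=N^{-1}\tr E_{11}G_\eta BG_{y_2}B^*G_{y_3}=O_*(\psi).
\]
The last bound uses $E_{11}/N=(N\bar\eta)^{-1/2}B_{(0,1,1)}$. Put $r_j=\tr B_{(k,1,j)}^*P$, $y=y_n$, $v'=v_y$ and $b'=b_y$. Insert \eqref{eq:S} into the remaining terms. The Fourier coefficients from the second block row of $P$ cancel, because $\kappa(\eta+v)=v$. Up to $O_*(\psi)$, \eqref{eq:ward} thus equals $(\mc Mr)_j+\delta_{jl}\varsigma$, where
\begin{gather*}
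\mc M=\begin{pmatrix}ia_1&p_1\\p_2&ia_2\end{pmatrix},\qquad a_1=\frac{y+(1-\kappa|\hat S|^2)v'}{\lambda_1^2},\qquad a_2=\frac{y+(1-\kappa|\hat T|^2)v'}{\lambda_2^2},\\
p_1=\frac{\bar z(1-\kappa\hat S)+b(\overline{\hat T}-\kappa\rho\hat S)+b'(\rho-\kappa\hat S\overline{\hat T})}{\lambda_1\lambda_2},\qquad p_2=\bar p_1+\frac{\overline{\hat S}d-\hat T\bar d}{\lambda_1\lambda_2},
\end{gather*}
and $\hat S,\hat T,\lambda_j$ are evaluated at $k$.

By Lemma \ref{lem:fourier}, $|\hat S-1|+|\hat T-\rho|+\bar\eta\leq C\lambda_1\lambda_2$. The numerator of $p_1$ vanishes at $(\kappa,\hat S,\hat T)=(1,1,\rho)$, so $p_1$ is regular. Moreover
\[
\overline{\hat S}d-\hat T\bar d=N^{-1/2}\lambda_2(0)\mf d+(\overline{\hat S}-1)d+(\kappa\rho-\hat T)\bar d,
\]
so $p_2-\bar p_1$ is regular, and is $O_*(\psi)$ by \eqref{eq:dsmall}. With $\Omega_j=1+y/\lambda_j^2$, the ratio $a_j/\Omega_j$ is regular as well. Hence \eqref{eq:SD} applies after division by $\Omega_j$, and gives
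\begin{equation}\label{eq:system}
(\mc Mr)_j+\delta_{jl}\varsigma=\Omega_j\,O_*(\psi^{1/6}),\qquad j=1,2.
\end{equation}
Step 3 shows that $a_j\asymp\Omega_j$ and $|p_1|\leq C$. Since $\det\mc M=-a_1a_2-|p_1|^2+o(1)$, the matrix $\mc M^{-1}\diag(\Omega_1,\Omega_2)$ is bounded. Therefore $|r|\leq C|\varsigma|+O_*(\psi^{1/6})$. The observables $B_{(k,2,l)}$ are treated by the substitution $(H_2,V_2,z)\mapsto(-H_2,-V_2,\bar z)$, which exchanges the two block indices. Every element of $\mc T_\eta$ is now bounded by a constant. The same holds at all larger scales, which proves \eqref{eq:improve}.

\medskip\noindent\emph{Step 5: conclusion.}
Part 1 and the first two bounds of part 2 follow from Step 3, $\Lambda_\eta\leq C$ and \eqref{eq:dyadic}. For the third bound, \eqref{eq:dyadic} gives
\[
\|\Gamma^{1/2}B_{\mf a}\Gamma^{1/2}\|^4\leq C\tr(\Gamma'B_{\mf a}\Gamma'B_{\mf a}^*)^2+C(N\eta)^{-2}.
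\]
The trace is a sum of $O(\log^4N)$ cyclic products with four resolvents. Rotate each so that its smallest scale comes first, and apply Step 4 at that scale. As $\beta$ is arbitrary, each product is $\prec\psi^{1/6}$.

In part 3 we may assume $\eta=y_1\leq y_2$ by symmetry. Then $1-\kappa=o(1-\rho)$, so \eqref{eq:v} gives $v=v_0+o(1)$, and likewise $v'=v_0+o(1)$. Take $k=0$, $j=l=2$ and $n=2$ in \eqref{eq:system}. Here $a_2=v_0+o(1)$ and $p_2=O(\sqrt{\eta/\tau})+o(1)=o(1)$. Hence $r_2=-1+o(1)$, which is the claim.
\end{proof}

The last lemma of this section passes to the scale of individual eigenvalues. Let $G_y(w)$ denote $G_y$ with $z$ replaced by $z+\ell w$.

\begin{lemma}[Microscopic estimates]\label{lem:micro}
Fix $R$ and $0<\zeta<1/10$. Take $\Gamma$ and the observables at scale $\eta=N^{-1+\zeta}$, and suppose $\ell\leq\lambda_2(0)/\sqrt N$. Simultaneously for $|w|\leq R$ and $1/(RN)\leq y\leq\eta$,
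\[
\|G_y(w)\|_*\prec N^\zeta,\qquad\tr B_{\mf a}G_y(w)\prec N^{2\zeta}\quad(k\neq0).
\]
For every modification of $\mbf H$, the entries of $G_y(w)$ are $\prec N^\zeta$.
\end{lemma}
\begin{proof}
Let $\Delta=\ell(wE_{12}+\bar wE_{21})$. Lemma \ref{lem:local} gives $\|\Gamma^{1/2}\Delta\Gamma^{1/2}\|=o(1)$ w.o.p., so $\|G_\eta(w)\|_*\leq2$ by the Neumann series. By the spectral theorem,
\[
|G_y(w)-G_\eta(w)|\leq(\eta/y)\Im G_\eta(w)\leq CN^\zeta\Gamma.
\]
This proves the first bound. The second follows from \eqref{eq:chain}, the identity $G_y(w)=G_\eta+G_\eta(\Delta+iy-i\eta)G_y(w)$, and $\|\Delta+iy-i\eta\|_\Gamma\prec N^{\zeta/2}$. A modification differs from an ensemble covered by these bounds in $O(1)$ entries, each $\prec W^{-1/2}$. Another Neumann series gives the last claim.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
In each case we expand $\det M(w)$ in an orthogonal series and pass to the limit term by term. The limit $Z$ will be the same as for a Gaussian ensemble of Lemma \ref{lem:gauss}. For these ensembles $A_{\mbf t}$ has the law of $A$, so Hurwitz's theorem identifies the zeros of $Z$ with $\Pi$.

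\paragraph{Case (S).}
Passing to a subsequence, we may assume that $v_0$ converges. Let $s_1\leq\dots\leq s_N$ be the singular values of $M(0)$. Subscripts $n$ (near) and $f$ (far) refer to the indices $j\leq K$ and $j>K$, and $\mbf s_n,\mbf s_f$ are the corresponding diagonal matrices. Let $\mc F$ be the $\sigma$-algebra generated by $H_1$, $H_2$ and the sum of the terms $j>K$ in the singular value decomposition of $M(0)$. Choose $\mc F$-measurable unitaries $\mathsf U,\mathsf V$ such that
\[
\mathsf U^*M(w)\mathsf V=\begin{pmatrix}M_n&0\\0&\mbf s_f\end{pmatrix}-wO,\qquad O=N\ell\,\mathsf U^*\mathsf V.
\]
The following two lemmas are proved in Section \ref{sec:sv}.

\begin{lemma}\label{lem:far}
There is $c>0$ such that, with probability $1-o(1)$,
\begin{gather}
v_0s_j=(\pi/2+o(1))j\quad(K<j\leq K^4),\qquad s_j\geq cj\quad(j>K),\label{eq:rigid}\\
v_0\|O_{nn}\|_2=(1+o(1))K,\qquad\|\mathsf DO\mathsf D\|\leq N^{-2c},\qquad\|\mathsf DO\mathsf D\|_2\leq N^c,\label{eq:overlap}
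\end{gather}
where $\mathsf D=\diag(K1_K,\mbf s_f)^{-1/2}$.
\end{lemma}

\begin{lemma}\label{lem:near}
Up to an error $o(1)$ in total variation, $M_n=U_1\mbf s_nU_2^*$, where $U_1,U_2$ are Haar unitaries independent of each other and of $(\mc F,\mbf s_n)$. The finite dimensional distributions of $(v_0s_j)$ converge to those of $(\mf b_j)$, and $\max_{j\leq K}j/s_j$ is tight.
\end{lemma}

We work on the $\mc F$-measurable event of Lemma \ref{lem:far}, with $|w|\leq2R$. Put $M_f=\mbf s_f-wO_{ff}$ and $\mc O(w)=wO_{nn}+w^2O_{nf}M_f^{-1}O_{fn}$. By \eqref{eq:overlap} we have $\|\mbf s_f^{1/2}M_f^{-1}\mbf s_f^{1/2}\|\leq2$. Hence
\begin{equation}\label{eq:schur}
\|O_{nf}M_f^{-1}\|+\|M_f^{-1}O_{fn}\|+\|M_f^{-1}\|_2=o(1),\qquad\|O_{nn}\|+\|\mc O(w)-wO_{nn}\|_2=o(K).
\end{equation}
Take $h_N=\det(\mathsf U\mathsf V^*)\det M_n\det M_f$. By Schur's formula and Lemma \ref{lem:near},
\begin{equation}\label{eq:seriesS}
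\frac{\det M(w)}{h_N(w)}=\frac{\det(M_n-\mc O(w))}{\det M_n}=\sum_{I\subset\{1,\dots,K\}}(-1)^{|I|}\frac{\det(U_1^*\mc O(w)U_2)_{II}}{\prod_{j\in I}s_j}.
\end{equation}
Condition on $\mc F$ and $\mbf s_n$. The terms are orthogonal, since the columns of $U_1$ can be multiplied by independent phases. Let $\mathrm e_k$ be the $k$-th elementary symmetric function of the eigenvalues. For $|I|=k$, Schur orthogonality on $\bigwedge^k\mathbb C^K$ and Maclaurin's inequality give
\[
\E|\det(U_1^*\mc OU_2)_{II}|^2=\binom Kk^{-2}\mathrm e_k(|\mc O|^2)\leq\big(k\|\mc O\|_2^2/K^2\big)^k\leq(Ck)^k.
\]
If $s_j\geq j/L$ for all $j$, the squared norms of the terms of \eqref{eq:seriesS} are therefore dominated by the terms of
\begin{equation}\label{eq:dom}
\sum_{I\subset\mathbb N}(C|I|)^{|I|}\prod_{j\in I}\frac{L^2}{j^2}=\sum_{k\geq0}\frac{(Ck\pi^2L^2)^k}{(2k+1)!}<\infty.
\end{equation}
Any fixed number of columns of $U_1$ and $U_2$ can be obtained by orthonormalising Gaussian vectors. In the singular bases of $O_{nn}$, the Lindeberg central limit theorem and \eqref{eq:schur} then show that every fixed corner of $v_0U_1^*\mc O(w)U_2$ converges to the corresponding corner of $w\Xi$. The tails of \eqref{eq:seriesS} are uniformly small in $L^2$ by \eqref{eq:dom}, and hence locally uniformly in $w$ by analyticity. Thus \eqref{eq:seriesS} converges in distribution to
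\[
Z(w)=\sum_{I\subset\mathbb N\text{ finite}}(-w)^{|I|}\frac{\det\Xi_{II}}{\prod_{j\in I}\mf b_j},\qquad Z(0)=1.
\]

It remains to prove \eqref{eq:tight}. Block elimination writes $\mathsf U^*M(w)\mathsf V$ as $\diag(M_n-\mc O,M_f)$ multiplied on each side by a unipotent matrix. By \eqref{eq:schur} these two factors are $1+o(1)$ in norm, so together they change each singular value by a factor of at most $2$. Using $\det(|M|^2+1)=|\det M|^2\det(1+|M|^{-2})$ and Lemma \ref{lem:det}, we get
\[
\frac{\det(|M(w)|^2+1)}{|h_N(w)|^2}\leq e^{4\|M_f^{-1}\|_2^2}\,\frac{\E_\Xi|\det(M_n-\mc O-2\Xi)|^2}{|\det M_n|^2}.
\]
For $k\leq K$ we have $\E(\|\Xi\|_2^2/K^2)^k\leq2^k$. The conditional expectation of the right side is therefore bounded by a series of the form \eqref{eq:dom}, which proves \eqref{eq:tight}.

\paragraph{Case (W).}
Let $x_a$ be the eigenvalues of $N(H_1-E)$, labelled increasingly with $x_0<0\leq x_1$. Put
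\[
p(w)=\prod_a\frac{x_a-w}{x_a-i},\qquad\mf s(w)=-\frac{p'(w)}{p(w)}=\sum_a\frac1{x_a-w},\qquad\mathsf K=\sup_{Y\geq1}|\mf s(iY)|,
\]
and $m=-E/2+i\sqrt{1-E^2/4}$. The next lemma is proved in Section \ref{sec:p}.

\begin{lemma}\label{lem:p}
The variable $\mathsf K$ is tight. We have $|\mf s(w)|\leq C\mathsf K$ for $\Im w\geq\max(1,|\Re w|)$, and
\begin{equation}\label{eq:growth}
|p(w)|\leq e^{C\mathsf K(1+|w|)},\qquad\sum_{|x_a|>L}x_a^{-2}\leq2\mathsf K/L\quad(L\geq1).
\end{equation}
The pair $((x_a),p)$ converges in distribution to a limit that depends only on $E$. In the limit, $\mf s(2^ni)\to m$ almost surely as $n\to\infty$.
\end{lemma}

Along a subsequence we may realise $((x_a),p,\mathsf K)$ so that they converge almost surely, and we condition on them. By the unitary invariance of $V_2$, the matrix $\sqrt{1+\tau}M(w)$ is unitarily conjugate to $\diag(x_a)-\hat w+J$. Here $\hat w=w+\alpha^2E/2+o(1)$, and $J$ is $i\alpha_N$ times an independent GUE matrix rescaled to unit variance, with $\alpha_N^2=N\tau$. Take $h_N=(1+\tau)^{-N/2}\prod_a(x_a-i)$.

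Let $\omega_I$ be obtained from the permutation expansion of $\det J_{II}$ by centring each factor $J_{ab}J_{ba}$ that comes from a $2$-cycle. The resulting monomials are orthogonal, also for different $I$, so $\E|\omega_I|^2\leq C^{|I|}|I|!$. Let $p_I(w)=p(w)/\prod_{a\in I}(x_a-w)$, and let $\gamma$ be a standard real Gaussian. Since $\E J_{ab}J_{ba}=-\alpha_N^2$, summing over the matchings formed by the subtracted means gives
\begin{equation}\label{eq:seriesW}
\frac{\det M(w)}{h_N}=\sum_I\omega_I\,\E_\gamma p_I(w'),\qquad w'=\hat w+\alpha_N\gamma.
\end{equation}
Let $\varrho^2$ be an exponential variable of mean $C$, so that $\E\varrho^{2k}=C^kk!$. With $w''=\Re w'+i\sqrt{(\Im w')^2+\varrho^2}$ we have
\begin{equation}\label{eq:gen}
\sum_I\varrho^{2|I|}|p_I(w')|^2=|p(w'')|^2.
\end{equation}
The squared $L^2$ norm of \eqref{eq:seriesW} is thus at most $\E_{\gamma,\varrho}|p(w'')|^2$, which is bounded uniformly in $N$ by \eqref{eq:growth}. The same argument applies to $J+2\Xi$, and with Lemma \ref{lem:det} this proves \eqref{eq:tight}.

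Restricting \eqref{eq:gen} to sets that contain an index with $|x_a|>L$ multiplies it by at most
\[
\min\Big(1,\sum_{|x_a|>L}\varrho^2/|x_a-w'|^2\Big).
\]
By \eqref{eq:growth} and dominated convergence, the tails of \eqref{eq:seriesW} are small uniformly in $N$, and each of its terms converges. Hence \eqref{eq:seriesW} converges locally uniformly in distribution to the same series $Z$ built from the limit in Lemma \ref{lem:p}.

To see that $Z\not\equiv0$, evaluate the limiting series at $\hat w=iY$ with $Y=2^n\to\infty$. Since $|\mf s'(w)|\leq|\mf s(w)|/\Im w$, we have $p(iY+u)/p(iY)\to e^{-mu}$ locally uniformly in $u$. Moreover $|p(w'')/p(iY)|\leq e^{C\mathsf K(1+|\gamma|+\varrho)}$. This follows from the bound on $\mf s$ if $\alpha|\gamma|\leq Y$, and from \eqref{eq:growth} and $|p(iY)|\geq1$ otherwise. After division by $p(iY)$, the term $I=\emptyset$ therefore tends to $e^{\alpha^2m^2/2}\neq0$. The sum of the other terms has squared norm at most $\E(|p(w'')|^2-|p(w')|^2)/|p(iY)|^2$, which tends to $0$ because $w''-w'\to0$. So $Z\not\equiv0$ almost surely. \qed

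\section{Analysis of the singular values}\label{sec:sv}
\begin{proof}[Proof of Lemma \ref{lem:far}]
For $Y>0$ we have $v_{Y/N}=\sum_jY/(s_j^2+Y^2)$. Part 1 of Lemma \ref{lem:local} gives $\#\{j:s_j\leq Y\}\leq CY$ for $Y\geq K^{1/2}$, hence $s_j\geq cj$ for $j>K$.

Take any sequence $Y\in[K^{2/3},K^{9/2}]$. By part 3, the measures $\mu=Y^{-1}\sum_j\delta_{s_j/Y}$ satisfy $\int a(s^2+a^2)^{-1}d\mu\to v_0$ for all $a>0$. The functions $(1+s^2)/(a^2+s^2)$ span a dense subspace of $C[0,\infty]$. So $\mu\to(2v_0/\pi)\,ds$ vaguely on $[0,\infty)$, which gives \eqref{eq:rigid}.

The bounds \eqref{eq:overlap} do not depend on the bases chosen in the near subspaces, so we may use the singular vectors. Part 3 then reads
\[
\sum_{i,j}|O_{ij}|^2\frac{Y_1}{s_i^2+Y_1^2}\frac{Y_2}{s_j^2+Y_2^2}=1+o(1).
\]
The same density argument shows that $K^{-2}\sum_{i,j}|O_{ij}|^2\delta_{(s_i,s_j)/K}\to(2/\pi)^2ds\,ds'$. Since $s_{K+1}/K\to\pi/(2v_0)$, this is the first claim of \eqref{eq:overlap}. The other two follow from part 2 at $\eta=K/N$, applied to $B_{(0,1,2)}$. Indeed, in these bases each diagonal block of $\Gamma$ dominates $cN\mathsf D^2$.
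\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:near}]
Since $t_1=\tau t_2$, we can write $A_{\mbf t}=A^\circ+X$. Here $A^\circ$ is a function of $(H_1,H_2)$, and $X$ has i.i.d.\ complex Gaussian entries of variance $t'/N$, with $t'=t/(1+\tau)\asymp K^6/N$. Under Lebesgue measure the singular vectors of a complex matrix are Haar distributed, and its singular values have density $\prod_js_j\prod_{i<j}(s_j^2-s_i^2)^2$. For $J>K$ consider the law of $U_1\mbf s_nU_2^*$, where $U_1,U_2$ are Haar and $\mbf s_n$ has density proportional to
\begin{equation}\label{eq:gibbs}
1_{0<s_1<\dots<s_{K+1}}\prod_{i\leq K}s_i\prod_{i\leq K,\ i<j\leq J}(s_j^2-s_i^2)^2.
\end{equation}
The conditional law of $M_n$ given $\mc F$ is this law with $J=N$, tilted by
\begin{equation}\label{eq:tilt}
\exp\Big(-\frac{\|M_n-M_n^\circ\|_2^2}{Nt'}\Big),\qquad M_n^\circ=N(\mathsf U^*(A^\circ-z)\mathsf V)_{nn}.
\end{equation}
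We claim that with probability $1-o(1)$,
\begin{equation}\label{eq:score}
\|M_n^\circ\|_2\leq K^{17/4}.
\end{equation}

To prove this, let $\mc X$ be the Hermitisation of $X-t'A_{\mbf t}$. Work at scale $\eta=K/N$, and put $\Theta^2=\tr\mc X\Gamma'\mc X\Gamma'$. The matrix Bernstein inequality \cite{Tr}, applied after truncating the entries, gives $\|\mc X\|\prec\sqrt t$. By \eqref{eq:dyadic} it follows that $\|\mc X\|_\Gamma\prec\Theta+\sqrt{Nt}$. We apply Lemma \ref{lem:ibp} to the noise $\mc X$ and $P=\Gamma'\mc X\Gamma'$. There are three contributions to $\E\Theta^2$.
\begin{itemize}
\item The derivative of $\mc X$ gives at most $C\sum_{x,y}\E\|\mc X_{xy}\|^2\max_a(\Gamma'_{aa})^2\prec Nt$.
\item The derivatives of $\Gamma'$ give $O(\log N)$ sums of the form $\sum\gamma\tr(B'G_{\pm y})\tr(BG_{\pm y}\mc X\Gamma')$, and their mirror images. In \eqref{eq:mass}, the nonzero momenta have total weight $O(Nt\delta^2)$. At momentum zero the diagonal observables have weight zero, by the choice of $t'$. The off-diagonal ones have weight $O(t/\lambda_2(0)^2)$, and for them $|\tr B'G_{\pm y}|\leq C\sqrt N\lambda_2(0)$ w.o.p. The total is $\prec Nt(\delta^2+(N\tau)^{-1/2})\|\mc X\|_\Gamma\leq\|\mc X\|_\Gamma$.
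\item The size of $\mc X$ is $O(Nt)$. Since $\|\Gamma^{1/2}\mc X\Gamma^{1/2}\|\prec N\sqrt t$, we have $[P]_2\prec N\sqrt t$, where modifications are handled by a Neumann series as in Lemma \ref{lem:micro}. The error term is thus $\prec(Nt)^{3/2}\delta\leq1$.
\end{itemize}
Hence $\E\Theta^2\prec Nt+(\E\Theta^2)^{1/2}$, and so $\E\Theta^2\prec K^6$. On the near singular subspaces $\Gamma'\geq c/\eta$, which gives $N\|(\mathsf U^*(X-t'A_{\mbf t})\mathsf V)_{nn}\|_2\leq CK\Theta$. We also have $N(\mathsf U^*A_{\mbf t}\mathsf V)_{nn}=M_n+zO_{nn}/\ell$, with $\|M_n\|_2\leq CK^{3/2}$ and $t'/\ell\leq C\sqrt{Nt}$. Therefore
\[
\|M_n^\circ\|_2=\|M_n-N(\mathsf U^*X\mathsf V)_{nn}\|_2\leq CK\Theta+CK^4,
\]
and \eqref{eq:score} follows from Markov's inequality.

On the support of \eqref{eq:gibbs} we have $\|M_n\|_2\leq CK^{3/2}$. By \eqref{eq:score}, the exponent in \eqref{eq:tilt} varies by $O(K^{3/2+17/4-6})=o(1)$ there. By \eqref{eq:rigid}, the factors with $j>K^4$ in \eqref{eq:gibbs} are constant up to $\exp(O(K^3\sum_{j>K^4}j^{-2}))=1+o(1)$. Up to $o(1)$ in total variation we may thus omit the tilt and take $J=K^4$. This proves the first assertion.

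The function $(a,b)\mapsto(b^2-a^2)^21_{0<a<b}$ is log-supermodular, since its support is a sublattice and $\partial_a\partial_b\log(b^2-a^2)>0$ there. By Lemma \ref{lem:preston}, the law \eqref{eq:gibbs} is stochastically increasing in $(s_{K+1},\dots,s_J)$. It is also covariant under dilations. Everything proved so far applies to an independent Ginibre matrix at $z=0$, for which $v_0=1$. By \eqref{eq:rigid}, for any $\theta>0$ we have $(1-\theta)s_j^G\leq v_0s_j\leq(1+\theta)s_j^G$ for all $K<j\leq J$, with probability $1-o(1)$. Consequently, uniformly over increasing $\phi:\mathbb R^K\to[0,1]$,
\[
\E\phi((1-\theta)\mbf s_n^G)-o(1)\leq\E\phi(v_0\mbf s_n)\leq\E\phi((1+\theta)\mbf s_n^G)+o(1).
\]
The remaining assertions now follow from Lemma \ref{lem:gauss}.
\end{proof}

\section{Analysis of $p(w)$}\label{sec:p}
\begin{proof}[Proof of Lemma \ref{lem:p}]
We use Section \ref{sec:prop} with $\tau=0$, $\mbf t=0$, $z=E$ and $\ell=1/N$. For $\Im w>0$, the resolvent $g(w)=(H_1-E-w/N)^{-1}$ is the sum of the $(1,1)$ and $(1,2)$ blocks of $G_{\Im w/N}(\Re w)$, and $\Gamma$ is of the form $1_2\otimes(\cdot)$. So Lemma \ref{lem:micro} applies to $g(w)$ and $g(\bar w)$, with the observables $b_q=\lambda_1(q)N^{-1/2}e_q$. We have $\mf s(w)=N^{-1}\tr g(w)$ and
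\[
1+(E+w/N)\mf s(w)=\frac1N\tr H_1g(w),\qquad\frac{S_{11}(x-y)}N=\frac1{N^2}+\sum_{q\neq0}\frac{\hat S(q)}{N\lambda_1(q)^2}(b_q)_{xx}(b_{-q})_{yy}.
\]
The coefficients in the last sum have total modulus $O(\delta^2)$. Let $F$ be a fixed polynomial in finitely many values $\mf s(w_j)$. Multiply the first identity by $F$, apply Lemma \ref{lem:ibp}, and bound the terms $q\neq0$ by \eqref{eq:chain} and Lemma \ref{lem:micro}. For sufficiently small $\zeta$, depending on $F$, we obtain
\begin{equation}\label{eq:loop}
\E\Big[(1+E\mf s(w)+\mf s(w)^2)F+\sum_j\partial_jF\,\partial_{w_j}\frac{\mf s(w)-\mf s(w_j)}{w-w_j}\Big]=O(N^{-c}).
\end{equation}
This holds uniformly when all arguments satisfy $|\Re w|\leq R$ and $1/R\leq|\Im w|\leq N^\zeta$. With $v=\Im m$, Lemma \ref{lem:BH} applies to $(\mf s(w/v)+E/2)/v$. Thus $(vx_a)$ converges to the sine process.

Now take $w=iY$ with $1\leq Y\leq N^\zeta$, and $F=\bar D$, where $D=1+E\mf s(w)+\mf s(w)^2$. Since $\sum_a|x_a-w|^{-3}\leq|\mf s(w)|/Y^2$, \eqref{eq:loop} gives $\E|D|^2\leq CY^{-2}\E(1+|D|)+O(N^{-c})$. Also $|D|=|\mf s-m||\mf s-\bar m|\geq v|\mf s-m|$. Hence
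\begin{equation}\label{eq:tail}
\E|\mf s(iY)-m|^2\leq C(Y^{-2}+N^{-c}).
\end{equation}
The inequality $|\mf s'|\leq|\mf s|/\Im w$ shows that $|\mf s|$ changes by a bounded factor over bounded hyperbolic distances. Summing \eqref{eq:tail} over dyadic $Y$, and using part 1 of Lemma \ref{lem:local} for $Y\geq N^\zeta$, we see that $\mathsf K$ is tight. The same inequality gives the bound on $\mf s$ in the cone.

The first bound in \eqref{eq:growth} follows by integrating $\mf s$ in the cone, since $|p(w)|\leq|p(\Re w+i(1+|w|))|$. The second follows from $\Im\mf s(iL)\leq\mathsf K$.

Finally, for $\Im w>0$ write
\[
\mf s(w)=\mf s(iL)+\sum_a\frac{w-iL}{(x_a-w)(x_a-iL)}.
\]
By \eqref{eq:growth} the sum converges jointly with the point process. By \eqref{eq:tail} we may replace $\mf s(iL)$ with $m$, at an $L^2$ cost $O(1/L)+o(1)$. Letting $L\to\infty$ determines the joint limit of $(x_a)$ and $\mf s$. The family $p$ is tight by \eqref{eq:growth}, and is determined by $\mf s$ and $p(i)=1$. The last claim of the lemma follows from \eqref{eq:tail} and the Borel--Cantelli lemma.
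\end{proof}

\section{Proof of Theorem \ref{thm2}}
Let $\mbf t$ be as in Theorem \ref{thm1}; it satisfies \eqref{eq:t} in both cases. Define
\[
L_y(w)=\log\det\big(N^2|A-z-\ell w|^2+y^2\big),
\]
and define $L^{\mbf t}_y(w)$ in the same way from $A_{\mbf t}$.

\begin{lemma}\label{lem:compare}
Let $\mu_1,\dots,\mu_n$ be finite signed measures in the variables $(y,w)$, with compact support in $(0,\infty)\times\mathbb C$. Let $F$ be smooth with bounded derivatives. Then
\[
\E F\Big(\int L\,d\mu_1,\dots,\int L\,d\mu_n\Big)-\E F\Big(\int L^{\mbf t}d\mu_1,\dots,\int L^{\mbf t}d\mu_n\Big)\to0.
\]
\end{lemma}
\begin{proof}
Choose $\vartheta_j\in[0,\pi/2]$ with $\sin^2\vartheta_j=t_j$. For $0\leq\theta\leq1$ put $H_j(\theta)=\cos(\theta\vartheta_j)H_j+\sin(\theta\vartheta_j)V_j$. Section \ref{sec:prop} applies along the whole path. The derivative of the expectation is $\E\tr\dot{\mc H}P$, where $P=\sum_i\partial_iF\int G_{y/N}(w)\,d\mu_i$.

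The noise $\dot{\mc H}$ has size $O(N(t_1+\sqrt\tau t_2))=O(N\sqrt t)$. With scalar prefactors independent of $x,y$, and $l\neq j$,
\[
\E(\dot H_j)_{xy}H_j(\theta)_{yx}=O(t_j)\big(N^{-1}-S_{jj}(x-y)\big),\qquad\E(\dot H_j)_{xy}H_l(\theta)_{yx}=O(t_j)S_{jl}(x-y).
\]
By B1, none of these covariances has a component at momentum zero. By B1 and B2, $|\hat S_{12}(q)|\leq C\br q^2/(W|q|)$. Thus \eqref{eq:mass} is at most
\[
C\sum_{q\neq0}\Big(\frac t{\br qW|q|}+\frac{\sqrt t}{W|q|}\Big)\leq C\big(Nt\delta^2+\sqrt{Nt}\,\delta\big).
\]
Apply Lemma \ref{lem:ibp}. The derivative $\wt\partial P$ produces the two contractions \eqref{eq:contract}, with nonzero momenta only. By \eqref{eq:chain} and Lemma \ref{lem:micro}, these contractions and the error term are all $O(N^{C\zeta}\sqrt{Nt}\,\delta)$. The exceptional events are negligible because $\|G_{y/N}(w)\|\leq CN$. Since $\sqrt{Nt}\,\delta\leq N^{-\epsilon/2}$, the claim follows for small $\zeta$.
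\end{proof}

We now pass from regularised determinants to eigenvalues; no estimate on the least singular value is needed. Fix $R$, and let $u$ be the harmonic function on $|w|<R$ with boundary values $L_1$. Multiplying $\det(A-z-\ell w)$ by an analytic function without zeros, we obtain an analytic $f_N$ on this disc with $|f_N|^2=e^{L_0-u}$. By Lemma \ref{lem:det} we have $L_1\leq u$, and for $0<y\leq1$,
\begin{equation}\label{eq:sandwich}
|f_N|^2\leq e^{L_y-u}\leq\min(1,|f_N|^2+y^2).
\end{equation}
Define $u^{\mbf t}$ and $f_N^{\mbf t}$ likewise. By Montel's theorem, every subsequence has a further subsequence along which $f_N\to f$ and $f_N^{\mbf t}\to f^{\mbf t}$ in distribution.

Each $L_y(w)-u(w)$ is of the form $\int L\,d\mu$. Applying Lemma \ref{lem:compare}, and then letting $y\to0$ in \eqref{eq:sandwich}, shows that $|f|$ and $|f^{\mbf t}|$ have the same finite dimensional distributions. Hence they have the same law.

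The function $u^{\mbf t}-\log|h_N|^2$ is the Poisson integral of the logarithm of the integrand in \eqref{eq:tight}. On compact subsets of the disc it is therefore bounded above by a tight random variable. Since
\[
|f_N^{\mbf t}|^2=|\det M/h_N|^2\exp\big(-u^{\mbf t}+\log|h_N|^2\big),
\]
Theorem \ref{thm1} implies that $f^{\mbf t}\not\equiv0$ almost surely. The functions $f_N^{\mbf t}$ and $\det M/h_N$ have the same zeros. By Hurwitz's theorem, the zeros of $f^{\mbf t}$ thus have the law of $\Pi$ restricted to the disc. The modulus of an analytic function determines its zeros and their multiplicities, so the same holds for $f$. By Hurwitz's theorem again, the zeros of $f_N$ converge in distribution to $\Pi$ in the disc. These zeros are the points $(z_j-z)/\ell$, and $R$ was arbitrary. \qed

\end{document}
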